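\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\eq}{eq}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Playing Mastermind with the Optimal Leading Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Mastermind with $n$ positions and $k$ colors. The order of magnitude of the optimal number of guesses is known, but its leading constant has been open even for $k=2$. We prove that for all $2\le k\le n$, with or without white answer-pegs, the optimal expected number of guesses is $(2+o(1))\,n\log k/\log n+\Theta(k)$. Thus the leading constant is $2$ whenever $k=o(n)$, and it is strictly larger when $k=\Theta(n)$. For $k=n$ the optimum lies between $(2+c)n$ and $5.7n$, where $c>0$ is a constant. The case $k=2$ shows that adaptivity does not improve the leading term in the coin-weighing problem of Erd\H os and R\'enyi.
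\end{abstract}

\section{Introduction}

How much can one learn from a single numerical answer? The classic test case for this question is to find the counterfeit coins among $n$ coins with a spring scale, which amounts to playing Mastermind with two colors. Since the 1960s it has been known that $(2+o(1))n/\log n$ weighings are optimal if they must be fixed in advance~\cite{ER,Lin,CM}. For weighings that may depend on earlier answers, the best lower bound has been only half as large.

With many colors, such adaptivity is essential. For $n$ positions and $n$ colors, Doerr, Doerr, Sp\"ohel, and Thomas~\cite{DDST} gave an adaptive strategy with $O(n\log\log n)$ guesses and showed that non-adaptive ones need $\Omega(n\log n)$. Martinsson and Su~\cite{MS} later reached the optimal order $O(n)$.

We determine the leading constant of the adaptive game for every $k=o(n)$, and we show that the resulting formula fails once $k$ is proportional to $n$.

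\subsection{Mastermind}

Let $[k]:=\{1,\dots,k\}$. Codemaker hides a code $z\in[k]^n$. Codebreaker guesses strings $x\in[k]^n$ until he guesses $z$. Each guess earns $\eq(z,x):=|\{i: z_i=x_i\}|$ black answer-pegs. In the classic version it also earns white pegs, so that the total number of pegs is the maximum of $\eq(z,x')$ over all rearrangements $x'$ of $x$.

Following~\cite{DDST}, we write $b(n,k)$ for the least worst-case expected number of guesses of a randomized strategy that sees only black pegs. We write $bw(n,k)$ for the same quantity with both kinds of pegs, so $bw(n,k)\le b(n,k)$. The logarithm $\log$ is binary. Throughout, $n$ is sufficiently large, and all asymptotic notation is uniform in $k$.

\subsection{Previous Results}

Counting the possible answers gives $b(n,k)\ge n\log k/\log(n+1)$. Chv\'atal~\cite{Chv} showed that random guessing matches this up to a constant factor if $k\le n^{1-\eps}$ for a fixed $\eps>0$. The main theorem of~\cite{DDST} gives $O(n\log(\log n/\log(n/k)))$ guesses for $k=o(n)$ and $O(n\log\log n+k)$ guesses for $k=\Omega(n)$. Martinsson and Su~\cite{MS} proved $b(n,k)=\Theta(n\log k/\log n+k)$, and Martinsson~\cite{Mar} obtained the same order deterministically.

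For non-adaptive strategies and fixed $k$, the optimum is $(2+o(1))n\log k/\log n$. For $k=2$ this is due to Erd\H os and R\'enyi~\cite{ER}, Lindstr\"om~\cite{Lin}, and Cantor and Mills~\cite{CM}; see Cohen~\cite{Coh} for a recent refinement. The general case is due to Jiang and Polyanskii~\cite{JP}. Whether adaptive strategies can beat the constant $2$ for $k=2$ is posed as an open problem in each of~\cite{DDST,MS,Mar}. For $k=n$, no lower bound asymptotically better than $n$ was known~\cite{MS}.

\subsection{Our Contribution}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together show that, for all $2\le k\le n$, both $b(n,k)$ and $bw(n,k)$ are
\begin{equation}\label{eq:main}
(2+o(1))\,\frac{n\log k}{\log n}+\Theta(k).
\end{equation}

For $k=o(n)$ the second term is negligible, so \eqref{eq:main} is an asymptotic formula. In particular, for fixed $k$ the non-adaptive strategies mentioned above are asymptotically optimal among all strategies. Once the number of counterfeit coins is known, a weighing and a two-color guess carry the same information. Hence adaptive coin weighing needs $(2+o(1))n/\log n$ weighings, even on average.

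One might expect the formula to extend to $b(n,n)=(2+o(1))n$. It does not: for an absolute constant $c>0$ we prove
\[
(2+c)n\le bw(n,n)\le b(n,n)\le 5.7n .
\]

For $k=\omega(n)$ it is easy to see that $b(n,k)=(1+o(1))k$ (Section~\ref{sec:remarks}). So $k=\Theta(n)$ is the only range in which the leading constant of the black-peg game remains undetermined. We also leave open whether our upper bound can be attained deterministically when $k$ grows.

\subsection{Related Work}

Our strategy builds on that of Martinsson and Su~\cite{MS}. From them we take the binary search for the occurrences of each color, and the idea of merging search steps of different levels by the Cantor--Mills recursion~\cite{CM}. Charging a question according to the range of its answer is an idea of Martinsson~\cite{Mar}, and dummy colors are used in~\cite{DDST}. We add a Fibonacci recursion for questions with large answers, and a schedule that loses only a $1+o(1)$ factor in the leading term.

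Entropy proofs of non-adaptive lower bounds appear in~\cite{Pip,DDST}. Our adaptive bound is inspired by the dependence balance method of Hekstra and Willems~\cite{HW}, which limits the gain from feedback in multiple-access channels; see also~\cite{SGK}. The proofs below use no results from these papers.

\subsection{Organization of this paper}

Section~\ref{sec:upper} contains Codebreaker's strategy. Section~\ref{sec:lower} contains the lower bounds and can be read independently.

\section{An Adaptive Strategy with Leading Constant Two}\label{sec:upper}

\begin{theorem}\label{thm:upper}
For black-peg Mastermind the following holds.
\begin{itemize}
\item If $2\le k\le n$, then $b(n,k)\le(2+o(1))\,n\log k/\log n+O(k)$.
\item We have $b(n,n)\le 5.7n$.
\end{itemize}
\end{theorem}

\subsection{Main Ideas}

We halve the board repeatedly and count each color in each part. While the parts have more than $n/k$ positions, these counts amount to only $O(n)$ bits in total. In each of the remaining $\log k$ levels there are at most $n$ questions, and most of them ask on which side a single peg lies.

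Two guesses can evaluate two arbitrary signed sums of such questions together with one extra yes/no question, provided that the three use disjoint positions. Iterating this along a binary tree, $m$ guesses answer $m/2$ questions in every layer of the tree. With $m=n^{1-o(1)}$ we obtain about $\frac12\log n$ bits per guess, which explains the constant~$2$.

The difficulty is that the nodes of the tree need disjoint parts of the board. From one layer to the next the number of nodes doubles, and from one level to the next the size of a question halves. If consecutive layers serve consecutive levels, then every layer occupies about $k$ positions, which is too much for $k$ close to $n$. We therefore let the level advance faster than the layer by an extra $\eps$ per step. The space requirements then form a geometric series with sum $O(k/\eps)$. So $\eps=O(k/n)$ suffices, at a price of $O(\eps n)=O(k)$ guesses. To keep all layers busy, we send the colors through the levels in batches.

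\subsection{Few Colors}

For small $k$, the random guessing of~\cite{ER,Chv} is good enough.

\begin{lemma}\label{lem:few}
If $2\le k\le 2^{\sqrt{\log n}}$, then $b(n,k)\le(2+o(1))\,n\log k/\log n$.
\end{lemma}

\begin{proof}
Ask $N:=\lceil 2(n\log k+\log n)/\log(n/(k\log^3n))\rceil$ independent uniform guesses. Let $z'$ differ from $z$ in $d\ge1$ positions. For a uniform guess $x$, the difference $\eq(z,x)-\eq(z',x)$ is a sum of $d$ independent terms. Each is $+1$ or $-1$ with probability $1/k$ each, and $0$ otherwise. Let $\pi_d$ be the probability that the sum vanishes. Conditioning on all terms but one gives $\pi_d\le1-1/k$. Conditioning on the number $V$ of nonzero terms, which is binomial with parameters $d$ and $2/k$, gives
\[
\pi_d\le\E[(V+1)^{-1/2}]\le\E[1/(V+1)]^{1/2}\le\sqrt{k/d}.
\]
At most $(nk)^d$ codes are within distance $d$ of $z$. We split the range of $d$ at $4k$ and at $n/\log^3n$. The expected number of wrong codes consistent with all answers is then at most
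\[
(nk)^{4k}e^{-N/k}+2^{2n/\log^2n}\,2^{-N}+k^n\Big(\frac{k\log^3n}{n}\Big)^{N/2}=o(1).
\]
We repeat the procedure until $z$ is determined, and then guess $z$.
\end{proof}

\subsection{Precise Description of Codebreaker's Strategy}

From now on let $2^{\sqrt{\log n}}<k\le n$ and $L:=\lceil\log n\rceil$. We describe one \emph{attempt}. If it fails, Codebreaker starts an independent new one.

\subsubsection{Random Codes and Dummy Colors}

Codebreaker renames the colors at each position by an independent random cyclic shift. We may therefore assume that $z$ is uniform in $[k]^n$.

Next he finds for each position a \emph{dummy color}, that is, a wrong one. He splits the positions into $\lceil n/k\rceil$ sets of size at most $k$. For each set he asks $10L$ guesses that are uniformly random on the set and equal to $1$ elsewhere, and he keeps the entries of one with the smallest answer. Each guess is wrong on the entire set with probability at least $(1-1/k)^k\ge1/4$. So this step fails with probability at most $n(3/4)^{10L}=O(n^{-3})$. It uses $O(nL/k)=o(n/\log n)$ guesses.

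\subsubsection{Solving Many Tasks at Once}

Identify position $i$ with the point $(i-1)/n$. A \emph{block of level $d$} is an interval $B=[s2^{-d},(s+1)2^{-d})\subseteq[0,1)$ with $s$ an integer, and $|B|=2^{-d}$ is its length. It contains at most $n|B|+1$ positions. If $d<L$ this is at most $2n|B|$, and if $d=L$ the block contains at most one position.

Let $v(c,B)$ be the number of positions $i$ in $B$ with $z_i=c$. A \emph{task} of level $d<L$ is a pair $(c,B)$, where $B$ has level $d$ and the \emph{weight} $v(c,B)$ is positive. Its \emph{value} is $v(c,B')$, where $B'$ is the left half of $B$. A task is \emph{available} once its weight is known, and \emph{solved} once its value is known. Solving the level-$d$ tasks of a color makes its tasks of level $d+1$ available. Solving all tasks determines $z$. The \emph{cost} of a task of weight $v$ is
\[
\gamma(v):=2\lceil\log(v+1)\rceil .
\]
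We have $\gamma(1)=2$ and $\gamma(v)\le3\sqrt v$, and $\gamma(v)\le2v(v-1)$ for $v\ge2$.

A \emph{form} is a sum, with signs $\pm1$, of the values of available tasks whose blocks are pairwise disjoint. One guess evaluates a form. Indeed, for a task $(c,B)$ with sign $+1$ we put $c$ on the left half of $B$. For sign $-1$ we put $c$ on the right half, which contributes the known weight minus the value. All other positions get dummy colors.

\begin{lemma}\label{lem:tree}
Consider a rooted tree with $m$ leaves in which nodes of equal depth have equally many children, namely zero, two, or four. Let $\ell(u)$ be the number of leaves in the subtree of $u$. Suppose that some inner nodes $u$ hold pairwise disjoint blocks, and that each of them is assigned available tasks inside its block, of total cost at most $\ell(u)$. Suppose also that nodes with two children are assigned only tasks of weight one. Then $m$ guesses solve all assigned tasks.
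\end{lemma}

\begin{proof}
For each node $u$ we construct a list of $\ell(u)$ forms that involve only the tasks assigned in the subtree of $u$ and that determine their values. The list of the root proves the lemma. A leaf gets the zero form.

For an inner node $u$, interleave the lists of its children cyclically. For each task of $u$, say of weight $v$, reserve $\gamma=\gamma(v)$ consecutive entries $x_1,\dots,x_\gamma$ of this list, using different entries for different tasks. Put $x_0:=0$, let $x_{\gamma+1}$ be the value of the task, and replace the reserved entries by
\[
y_t:=x_{t+1}-x_t-x_{t-1},\qquad t=1,\dots,\gamma .
\]
The list entries occurring in one $y_t$ come from different children, because either $u$ has four children or $\gamma=2$. Hence $y_t$ is a form.

Let $F_1=F_2=1,F_3=2,\dots$ be the Fibonacci numbers. By induction, $x_t-F_tx_1$ is a fixed integer combination of $y_1,\dots,y_{t-1}$. Thus the $y_t$ determine $x_{\gamma+1}$ modulo $F_{\gamma+1}$. As $0\le x_{\gamma+1}\le v<2^{\gamma/2}\le F_{\gamma+1}$, they determine $x_{\gamma+1}$, then $x_1$, and then all $x_t$. So the new list determines the values of the tasks of $u$ and of the children's forms.
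\end{proof}

\subsubsection{The Schedule}

We set
\[
a:=2\lceil100L/\log k\rceil,\qquad R:=2^{a+2\lceil\log L\rceil},\qquad P:=L^2 .
\]
Let $m$ be the largest power of two with $Rm\le n/L^4$, and put
\[
h:=\log m-\lceil4\log L\rceil,\qquad S:=\Big\lceil\frac{(2+4/L)\,n}{PRm}\Big\rceil .
\]
Then $a=O(\sqrt L)$, $S=\Theta(L^2)$, and $10\log L\le L-h=O(\sqrt L)$. Finally, let
\[
d_0:=\max\{\lfloor\log(n/k)\rfloor,\,a+4\},\quad \eps:=2^{a+4-d_0},\quad
\theta:=\frac{L-d_0}{h-a}+\eps,\quad Q:=\lceil\theta P\rceil .
\]
Either $\eps=1$ or $L-d_0\ge\log k$, so $\theta\ge(\log k)/L$.

A task is \emph{light} if it has weight one and level at least $d_0$. All other tasks are \emph{heavy}. We split the colors into $SP$ \emph{groups} whose sizes differ by at most one. These form $S$ \emph{batches}, numbered $1,\dots,S$, and the groups of each batch are numbered $0,\dots,P-1$.

We use the tree with $m$ leaves in which the nodes of the top $a/2$ layers, called \emph{heavy nodes}, have four children, and all other inner nodes have two. For $a\le j<h$, \emph{layer $j$} means the layer with $2^j$ nodes.

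For each $\varphi\in\{0,\dots,Q-1\}$ we define a \emph{layout}. Every heavy node receives a block of length $2^{-a}$ and is \emph{responsible} for heavy tasks. For $a\le j<h$, define integers $d$ and $g$ by
\begin{equation}\label{eq:resp}
(j-a)Q+\varphi=(d-d_0)P+g,\qquad 0\le g<P .
\end{equation}
If $d\ge L$, layer $j$ is idle. Otherwise its nodes are responsible for the light tasks of level $d$ whose color has group number $g$. The layer then receives a block of length $w:=\max\{2^{j-d},1/R\}$, which is cut into $2^j$ equal blocks, one for each node. Since $(h-a)Q\ge(L-d_0)P$, every pair $(d,g)$ with $d_0\le d<L$ arises from exactly one pair $(j,\varphi)$.

By Claim~\ref{cl:space} below, the lengths in a layout sum to at most $1$. They are powers of two, so placing them from left to right in decreasing order gives disjoint blocks.

For $\sigma\in\{0,1\}^{\log R}$, we \emph{shift} a layout by adding $\sigma$ modulo $2$ to the first $\log R$ binary digits of every point. This maps disjoint blocks to disjoint blocks. A block of length $w\ge1/R$ is mapped to any given block of that length for exactly $wR$ values of $\sigma$.

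After finding the dummy colors, the attempt proceeds as follows.
\begin{enumerate}
\item Ask the $k$ monochromatic guesses. Then solve the tasks of levels below $a+4$ with one guess each.
\item Play \emph{rounds} $t=1,\dots,S+L$. A task of level $d\ge a+4$ is \emph{due} in round $t$ if its color is in batch $t-d$. In each round go through all $QR$ shifted layouts. In each of them, assign greedily to every node $u$, up to total cost $\ell(u)$, unsolved due tasks that lie in its block and for which it is responsible. Solve these tasks with $m$ guesses by Lemma~\ref{lem:tree}.
\item Guess the code that has been found.
\end{enumerate}
The attempt fails if a decoded value is impossible, if a round leaves a due task unsolved, or if the last guess is wrong. Due tasks are available, because the preceding level of their color was solved in the preceding round or in Step~1.

\subsection{Proof of Theorem~\ref{thm:upper}}

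We first check that the layouts fit on the board, and then that each round has enough capacity.

\begin{claim}\label{cl:space}
In every layout, the lengths of the blocks sum to at most $1$.
\end{claim}

\begin{proof}
The $(2^a-1)/3$ heavy nodes need total length less than $1/3$. For layer $j=a+i$ put $x:=i/(h-a)\in[0,1]$. By \eqref{eq:resp} we have $d\ge d_0+i\theta-1$, that is,
\[
d-j\ge(1-x)(d_0-a)+x(L-h)+i\eps-1\ge\min\{d_0-a,\,L-h\}+i\eps-1 .
\]
Hence $2^{j-d}\le\frac{\eps}{8}2^{-i\eps}+2L^{-10}$. As $0<\eps\le1$, we have $\sum_{i\ge0}2^{-i\eps}\le2/\eps$. The layers therefore need total length at most $1/4+2L^{-9}+L/R=1/4+o(1)$.
\end{proof}

\begin{claim}\label{cl:load}
An attempt fails with probability $O(n^{-3})$.
\end{claim}

\begin{proof}
If the dummy colors are indeed wrong colors, all decoded values are correct. It thus suffices to bound the probability that $z$ produces more due tasks than some round can solve.

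\emph{Light tasks.} Fix a level $d\ge d_0$ and a group of colors, and let $(j,\varphi)$ be the responsible pair. Let $J$ be a block of length $w2^{-j}$; this length is at least $2^{-d}$. In $wR$ of the shifts of layout $\varphi$, some node of layer $j$ holds $J$, and each time it can take $m2^{-j-1}$ light tasks. So the capacity for $J$ in one round is
\[
\kappa:=Rm|J|/2\ge m2^{-h}\ge L^4 .
\]
The number of tasks in question inside $J$ is at most the number of positions in $J$ whose color is in the group. This number is binomially distributed. Both $n|J|$ and $k/(SP)$ exceed $L^2$, so its mean is at most
\[
(1+L^{-2})^2\,\frac{n|J|}{SP}\le\frac{(1+L^{-2})^2\,\kappa}{1+2/L}\le\frac{\kappa}{1+1/L}.
\]
By the Chernoff bound it exceeds $\kappa$ with probability $e^{-\Omega(L^2)}$.

\emph{Heavy tasks.} Fix a round and a block $J$ of level $a$, and put $\nu:=n2^{-a}/S=n^{1-o(1)}$. Each heavy node $u$ holds $J$ exactly $QR2^{-a}$ times. Costs are $O(L)$, whereas $\ell(u)=n^{1-o(1)}$. So if a due heavy task in $J$ stays unsolved, then each time $u$ took tasks of total cost at least $\ell(u)/2$. The values $\ell(u)$ of the heavy nodes sum to $am/2$, and $QRm\ge2\theta n/S$. The total cost $\Gamma$ of the due heavy tasks in $J$ then satisfies
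\[
\Gamma\ge QR2^{-a}\cdot\frac{am}4\ge\frac{a\theta}{2}\,\nu\ge100\nu .
\]

We show that this is unlikely. Put $\lambda_d:=n2^{-d}/k$. A batch has at most $2k/S$ colors, so at most $(2k/S)2^{d-a}=2\nu/\lambda_d$ pairs $(c,B)$ of level $d$ can contribute to $\Gamma$. Each $v(c,B)$ is binomial with mean at most $2\lambda_d$.

If $a+4\le d<d_0$, then $d_0=\lfloor\log(n/k)\rfloor$ and $\lambda_d\ge2^{d_0-d}$. By $\gamma(v)\le3\sqrt v$, a pair contributes at most $3\sqrt{2\lambda_d}$ in expectation. If $d\ge d_0$, then $\lambda_d\le2^{1+d_0-d}$, and only weights $v\ge2$ count. By $\gamma(v)\le2v(v-1)$, a pair contributes at most $8\lambda_d^2$ in expectation. Thus
\[
\E[\Gamma]\le2\nu\Big(3\sqrt2\sum_{s\ge1}2^{-s/2}+8\sum_{s\ge0}2^{1-s}\Big)\le86\nu .
\]
Changing one $z_i$ changes at most $2L$ weights, each by one, so it changes $\Gamma$ by at most $8L$. The bounded differences inequality gives $\Pr[\Gamma\ge100\nu]\le\exp(-\Omega(\nu^2/(nL^2)))=\exp(-n^{1-o(1)})$.

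A union bound over the polynomially many events considered proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:few} we may assume $k>2^{\sqrt{\log n}}$. By Claim~\ref{cl:load} it suffices to count the guesses of one attempt. Step~1 uses at most $k2^{a+4}$ guesses. Step~2 uses
\begin{equation}\label{eq:rounds}
(S+L)QRm\le(2+O(1/L))\,n\,(\theta+L^{-2})
\end{equation}
guesses, where
\[
\theta\le\frac{\log k+2}{L-O(\sqrt L)}+\frac{2^{a+5}k}{n}.
\]
The total is at most $(2+o(1))n\log k/\log n+O(2^ak)$. If $k\ge\sqrt n$, then $a=O(1)$. Otherwise $2^ak\le n^{1/2+o(1)}$ is negligible. This proves the first statement.

For $k=n$ we choose $a:=0$, $d_0:=2$, and $\theta:=1.51$ instead, and define $R,P,m,h,S,Q$ by the same formulas. There are now no heavy nodes. In Step~1 we solve all heavy tasks with one guess each. This is possible level by level, since the task preceding a heavy task is heavy. Only the light tasks, of all levels $d\ge2$, become due in Step~2.

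We still have $(h-a)Q\ge(L-d_0)P$. The lengths in a layout sum to at most $L/R+\sum_{j\ge0}2^{j-2-\lfloor1.51j\rfloor}$. This is less than $1$, because $L/R=o(1)$ and the series is a constant strictly below $\sum_{j\ge0}2^{j-2-\lfloor1.5j\rfloor}=1$. The analysis of light tasks is unchanged. By \eqref{eq:rounds}, Step~2 uses at most $(3.02+o(1))n$ guesses.

The expected numbers of tasks of levels $0$ and $1$ are $(1-e^{-1}+o(1))n$ and $(2-2e^{-1/2}+o(1))n$. A heavy task of level $d\ge2$ requires two equally colored positions in one block, and the expected number of such pairs is at most $n2^{-d-1}$. Runs with faulty dummy colors ask $O(nL)$ guesses and contribute $o(1)$ to the expectation. Hence Step~1 takes at most
\[
\big(1+(1-e^{-1})+(2-2e^{-1/2})+\tfrac14+o(1)\big)\,n<2.67n
\]
guesses in expectation, and the second statement follows.
\end{proof}

\section{Lower Bounds for Adaptive Strategies}\label{sec:lower}

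The following bounds hold even when white answer-pegs are given.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,c'>0$ such that the following holds.
\begin{itemize}
\item[(i)] If $2\le k\le n$, then $bw(n,k)\ge\big(2-O\big(\frac{\log\log n}{\log n}\big)\big)\frac{n\log k}{\log n}$.
\item[(ii)] If $c'n/\log n\le k\le n$, then $bw(n,k)\ge2n+ck$.
\end{itemize}
\end{theorem}

For $k<c'n/\log n$ we have $k=o(n\log k/\log n)$. So the two parts together give the lower bound in \eqref{eq:main}.

The idea behind (i) is as follows. An answer can carry much more than $\frac12\log n$ bits only if it deviates from its prediction by much more than $\sqrt n$. Such a deviation forces a large move of the conditional mean of the code. This mean is a bounded martingale, so it cannot make many large moves.

\subsection{Entropy and Prediction Errors}

Let $Z$ be uniform in $[k]^n$. A randomized strategy is a mixture of deterministic ones. It therefore suffices to fix a deterministic winning strategy and to bound $T:=\E[\tau]$, where $\tau$ is its number of guesses on $Z$. We measure the entropy $H$ with natural logarithms.

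A \emph{cell} is a pair $e=(i,c)\in[n]\times[k]$, and $X_e$ is the indicator of $Z_i=c$. Let $A_t$ be the set of the $n$ cells used in guess $t$, with $A_t:=\emptyset$ for $t>\tau$. The number of black pegs is $Y_t:=\sum_{e\in A_t}X_e$.

Let $W$ record how often each color occurs in $Z$. For $k\le n$ we have
\begin{equation}\label{eq:W}
H(W)\le\ln\binom{n+k-1}{n}\le\min\{2n,\ k\ln(n+1)\}.
\end{equation}
The white pegs of guess $t$ can be computed from $W$, $A_t$, and $Y_t$. Hence $W,Y_1,\dots,Y_{t-1}$ determine $A_t$, and $W$ together with all $Y_t$ determines $Z$.

\begin{lemma}\label{lem:entropy}
For each $t$, let $I_t$ be a discrete random variable that determines $A_t$. Put $\mu_t:=\E[Y_t\mid I_t]$ and $D:=\sum_t\E|Y_t-\mu_t|$. Then for every $\beta>0$,
\[
\sum_tH(Y_t\mid I_t)\le T\ln(1+2\beta)+D/\beta .
\]
\end{lemma}

\begin{proof}
For every real $\mu$ we have $\sum_{y\in\mathbb Z}e^{-|y-\mu|/\beta}\le1+2/(e^{1/\beta}-1)\le1+2\beta$. By Gibbs' inequality, an integer random variable $Y$ thus has entropy at most $\ln(1+2\beta)+\E|Y-\mu|/\beta$. Apply this to $Y_t$ given any value of $I_t$ for which $t\le\tau$. For the other values, $Y_t=0$. Summing over $t$ and using $\sum_t\Pr[\tau\ge t]=T$ gives the lemma.
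\end{proof}

\subsection{The Leading Term}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Let $I_t:=(W,Y_1,\dots,Y_{t-1})$ and $p_t(e):=\E[X_e\mid I_t]$. Since $I_t$ determines $A_t$, and $I_{t+1}$ also determines $Y_t$, we have
\[
\mu_t=\sum_{e\in A_t}p_t(e)\qquad\text{and}\qquad Y_t=\E[Y_t\mid I_{t+1}]=\sum_{e\in A_t}p_{t+1}(e).
\]
The Cauchy--Schwarz inequality gives $(Y_t-\mu_t)^2\le n\sum_e(p_{t+1}(e)-p_t(e))^2$. For each cell $e$ the sequence $p_t(e)$ is a martingale. Its increments are orthogonal, so $\sum_t\E[(p_{t+1}(e)-p_t(e))^2]\le\E[X_e^2]=1/k$. Summing over the $nk$ cells yields
\[
\sum_t\E[(Y_t-\mu_t)^2]\le n^2 .
\]
Only times $t\le\tau$ contribute to $D$, so Cauchy--Schwarz gives $D\le n\sqrt T$. By the chain rule and Lemma~\ref{lem:entropy} with $\beta=n/\sqrt T$,
\begin{equation}\label{eq:lead}
n\ln k-H(W)=\sum_tH(Y_t\mid I_t)\le T\big(1+\ln(1+2n/\sqrt T)\big).
\end{equation}
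Applying \eqref{eq:W} separately for $k\le\sqrt n$ and $k>\sqrt n$, we see that the left side is $(1-O(1/\ln n))\,n\ln k$. It is also at most $T\ln(n+1)$, whence $T\ge n/(2\ln n)$. So the right side of \eqref{eq:lead} is at most $\frac T2(\ln n+\ln\ln n+O(1))$, and (i) follows.
\end{proof}

\subsection{The Additional Term for Many Colors}

A strategy with about $2n$ guesses uses an average cell only $O(n/k)$ times. We will find a threshold $2^j$ such that unusually few cells are used $2^j$ times, and reveal these cells for free. As they are few, this gives away little information. The remaining cells are used so rarely that their contribution to the answers is too predictable to supply the rest.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Put $\eta:=e^{-29}$, $c':=64/\eta$, and $J:=\lceil32n/(\eta k)\rceil$. Then $2^J\le2\sqrt n\le\eta k$. We show that $T>2n(1+1/J)$, which gives (ii) with $c=\eta/32$. Suppose to the contrary that $T\le2n(1+1/J)\le4n$.

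\medskip\noindent\textbf{Step 1: the threshold.}
Let $N_s$ be the expected number of cells that occur in at least $2^s$ guesses, and put $u_s:=2^sN_s/(nk)$. A cell that occurs $r$ times satisfies $\sum_{s\ge0:\,2^s\le r}2^s\le2r$. Hence $\sum_{s\ge0}u_s\le2T/k\le8n/k$, and
\[
\sum_{j=1}^J\sum_{s=0}^j2^{-(j-s)/2}u_s\le4\sum_{s\ge0}u_s\le\eta J .
\]
We fix $j\in[J]$ for which the inner sum is at most $\eta$. Then
\begin{equation}\label{eq:u}
u_s\le\eta\,2^{(j-s)/2}\qquad\text{for }0\le s\le j .
\end{equation}

\medskip\noindent\textbf{Step 2: hints.}
The \emph{age} of a cell at time $t$ is the number of sets among $A_1,\dots,A_t$ that contain it. We expose $Z$ in steps, starting with $W$. For $t=1,\dots,\tau$ we first expose, one by one in order of position, the variables $X_e$ of those $e\in A_t$ whose age at time $t$ is exactly $2^j$. We call these \emph{hints}. Then we expose $Y_t$. The strategy is unchanged and ignores the hints. Which variable comes next is always determined by what has been exposed.

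Let $I_t$ be everything exposed before $Y_t$, and define $g$ by
\[
\sum_tH(Y_t\mid I_t)=n(j\ln2+g).
\]
We will show both $g\ge25$ and $g<25$.

For each cell $e$, the conditional expectation of $X_e$ is a martingale along the steps. For $0\le s\le j$ we define a stopping time $\sigma_s(e)$. Suppose that $e$ reaches age $2^s$ at time $t$. If $s<j$, then $\sigma_s(e)$ is the moment just before $Y_t$ is exposed. If $s=j$, it is the moment just before the hint $X_e$. If $e$ never reaches age $2^s$, then $\sigma_s(e)$ is the end of the process. Let $q_s(e)$ be the value of the martingale at $\sigma_s(e)$, and put
\[
f(x):=-x\ln x,\qquad U_s:=\sum_e\E[f(q_s(e))] .
\]

By optional stopping, $\sum_e\E[q_s(e)]=n$. If $e$ never reaches age $2^s$, then $q_s(e)\in\{0,1\}$ and $f(q_s(e))=0$. For the other cells we use $f(x)\le x\ln M+1/M$, which follows from $\ln y\le y$ with $y=1/(xM)$. This gives
\begin{equation}\label{eq:Uup}
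U_s\le n\ln M+N_s/M\qquad\text{for all }M\ge1 .
\end{equation}

A bit with mean $x$ has entropy at most $f(x)+x$. The conditional entropies of all hints therefore sum to at most $U_j+n$. The chain rule and \eqref{eq:W} give $n\ln k\le2n+(U_j+n)+n(j\ln2+g)$, that is,
\begin{equation}\label{eq:Ulow}
U_j/n\ge\ln(k2^{-j})-3-g .
\end{equation}
On the other hand, \eqref{eq:Uup} with $M=\eta k2^{-j}\ge1$ and \eqref{eq:u} give $U_j/n\le\ln(k2^{-j})+\ln\eta+1$. Hence $g\ge\ln(1/\eta)-4=25$.

For $s<j$ we combine \eqref{eq:Ulow} with \eqref{eq:Uup} for $M=k2^{-s}$. Using \eqref{eq:u}, $g\ge1$, and $x\ln2\le2^{x/2}$, we obtain
\begin{equation}\label{eq:diff}
(U_s-U_j)/n\le(j-s)\ln2+u_s+3+g\le6g\,2^{(j-s)/2}.
\end{equation}

\medskip\noindent\textbf{Step 3: the prediction errors.}
Let $p$ and $p'$ be the values of the martingale of a cell before and after one step. We have $p'\ln(p'/p)\ge2p'-2\sqrt{pp'}$. So, conditional on the past,
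\begin{equation}\label{eq:hell}
\E[f(p)-f(p')]=\E[p'\ln(p'/p)]\ge\E\big[(\sqrt{p'}-\sqrt p)^2\big].
\end{equation}

Let $p_t(e)$ and $p'_t(e)$ be the values just before and just after $Y_t$ is exposed. As in the proof of (i), $Y_t-\mu_t=\sum_{e\in A_t}(p'_t(e)-p_t(e))$. Cells of age at least $2^j$ have already been exposed and contribute nothing. For $0\le s<j$, let $\mathcal C_s$ be the set of pairs $(t,e)$ such that $e\in A_t$ has age in $[2^s,2^{s+1})$ at time $t$. Whether $(t,e)\in\mathcal C_s$ is determined by $I_t$.

For a fixed cell $e$, the steps belonging to $\mathcal C_s$ lie between $\sigma_s(e)$ and $\sigma_j(e)$. Summing \eqref{eq:hell} over all steps between these stopping times, and then over $e$, gives
\[
\E\sum_{(t,e)\in\mathcal C_s}\Big(\sqrt{p'_t(e)}-\sqrt{p_t(e)}\Big)^2\le U_s-U_j .
\]
Each cell occurs in at most $2^s$ pairs of $\mathcal C_s$, and exactly $n$ cells have $X_e=1$. Therefore
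\[
\E\sum_{(t,e)\in\mathcal C_s}\Big(\sqrt{p'_t(e)}+\sqrt{p_t(e)}\Big)^2
\le2\,\E\sum_{(t,e)\in\mathcal C_s}\big(p'_t(e)+p_t(e)\big)
=4\,\E\sum_{(t,e)\in\mathcal C_s}X_e\le4\cdot2^sn .
\]
By Cauchy--Schwarz and \eqref{eq:diff},
\[
D\le\sum_{s=0}^{j-1}2\sqrt{2^sn\,(U_s-U_j)}\le2n\sqrt{6g2^j}\,\sum_{r\ge1}2^{-r/4}\le26\,n\sqrt{g2^j}.
\]
We apply Lemma~\ref{lem:entropy} with $\beta=26\sqrt{g2^j}$. Since $j\le J$, it yields
\[
j\ln2+g\le2\Big(1+\frac1J\Big)\Big(\frac j2\ln2+\frac12\ln g+\ln53\Big)+1\le j\ln2+2\ln g+18 .
\]
Thus $g\le2\ln g+18$. This forces $g<25$, contradicting Step~2.
\end{proof}

\subsection{Two Remarks}\label{sec:remarks}

\paragraph{More colors than positions.}
For $k>n$, the monochromatic guesses leave at most $n$ colors, so $b(n,k)\le k+5.7n$. Conversely, fix a deterministic black-peg winning strategy. Let $r_i$ be the number of distinct colors tried at position $i$ up to and including the first use of $z_i$. The vector $(r_1,\dots,r_n)$ determines all answers, and hence $z$. So $z\mapsto(r_1,\dots,r_n)$ is a bijection of $[k]^n$. For a uniform code the game therefore lasts at least $\E[\max_ir_i]\ge kn/(n+1)$ guesses on average. This gives $b(n,k)=(1+o(1))k$ for $k=\omega(n)$.

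\paragraph{Few counterfeit coins.}
The method also applies when exactly $d$ of $N$ coins are counterfeit, where $d\le N/2$ and $d\to\infty$. Take the coins as cells, choose the counterfeit set uniformly, and let $\Lambda:=\ln\binom Nd$. Initially the values of $f$ sum to $d\ln(N/d)\le\Lambda$, and each weighing contains at most $d$ counterfeit coins. The argument of Step~3, without hints and with a single class of pairs, gives $D\le2\sqrt{dT\Lambda}$. As $\Lambda\le T\ln(d+1)$, we have $D\le\beta T$ for $\beta:=2\sqrt{d\ln(d+1)}$. Lemma~\ref{lem:entropy} now gives
\[
T\ge(2-o(1))\,\frac{\log\binom Nd}{\log d}.
\]
For $d=o(N)$ this matches the adaptive algorithm of Bshouty~\cite{Bsh}.

\end{document}
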